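# The critical exponent of a random hyperbolic surface with boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical exponent of a Weil–Petersson random hyperbolic surface of large genus with geodesic boundary, for every growth rate of the total boundary length. It is asymptotic in probability to the solution δ of

$$\frac{\text{boundary length}}{\text{area}}=\frac{\pi\delta}{1-\pi\delta\cot\pi\delta}.$$

Consequently, the surface with funnels attached has a spectral phase transition at boundary length 2π²g. We also find the limiting length spectrum, and the large genus asymptotics of Weil–Petersson volumes uniformly in all boundary lengths.

## 1. Introduction

Fix n ≥ 1. Let X be sampled from the Weil–Petersson probability measure on the moduli space $\mathcal M_{g,n}(L)$ of genus g surfaces with geodesic boundary lengths L = (L₁,…,Lₙ). Write $V_{g,n}(L)$ for the volume of this space, |L| = ΣLᵢ, and χ = 2g−2+n. The area of X is 2πχ.

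Attaching funnels gives a complete surface $\hat X=\mathbb H^2/\Pi$. The *critical exponent* $\delta_X$ is the exponential growth rate of the orbits of Π. It equals the growth rate of the number of closed geodesics, and the Hausdorff dimension of the limit set.

Throughout, g → ∞ and L = L(g) ∈ (0,∞)ⁿ is an arbitrary sequence. "With high probability" (whp) means with probability tending to 1. Define δ = δ(g,L) ∈ (0,1] by

$$\frac{|L|}{2\pi\chi}=\frac{\pi\delta}{1-\pi\delta\cot\pi\delta}.\tag{1}$$

The right side decreases from ∞ to 0 on (0,1]. Thus δ → 1 when |L| = o(g), and δ ∼ 12g/|L| when |L|/g → ∞.

**Theorem A.** *Suppose that $\min_i L_i\ge g^{-1-o(1)}|L|$. Then $\delta_X/\delta\to1$ in probability.*

The hypothesis holds automatically if n = 1, or if the Lᵢ are comparable. Some such hypothesis is needed, because a cusp forces $\delta_X>1/2$.

**Corollary B.** *Assume the hypothesis of Theorem A.*

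1. *Suppose |L|/g → c ∈ [0,∞]. If c < 2π², then whp the Laplacian of $\hat X$ has an L² eigenvalue, and the lowest one is δ(1−δ)+o(1). If c > 2π², then whp it has no L² eigenvalue.*
2. *A Kontsevich-random metric ribbon graph of genus g with face lengths L has critical exponent (12+o(1))g/|L| whp.*

**Theorem C.** *Let γ range over the primitive unoriented closed geodesics in the interior of X. For every sequence L, the point process {δ·ℓ(γ)} converges to the Poisson process on [0,∞) with intensity (cosh t − 1)dt/t.*

These results rest on a volume formula. Put

$$U(z)=\frac{\sin\pi z-\pi z\cos\pi z}{4\pi^3}.$$

Equation (1) says that χU′(δ)/U(δ) = |L|/2.

**Theorem D.** *Let σ² = −χδ²(log U)″(δ). Uniformly in L ∈ [0,∞)ⁿ,*

$$V_{g,n}(L)=(1+o(1))\,\frac{\Gamma(\chi)}{(2\pi)^{3/2}\,\sigma\,U(\delta)^{\chi}}\prod_{i=1}^n\frac{\sinh(\delta L_i/2)}{L_i/2}.$$

### Previous results

**Critical exponents.** Talbott [T] asked for the distribution of $\delta_X$. Building on work of Do and Mondello, he proved that for fixed g and L, the law of $\alpha\delta_X$ on $\mathcal M_{g,n}(\alpha L)$ converges as α → ∞ to the law of the critical exponent of a Kontsevich-random ribbon graph. He computed this limit numerically for g = n = 1. To my knowledge, the typical value in large genus was not known when |L| is of order g or larger.

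**Length spectra.** The Poisson process in Theorem C was found by Mirzakhani and Petri [MP] for closed surfaces. The same process was then found for ribbon graphs by Janson and Louf [JL] and by Barazer, Giacchetto and Liu [BGL], and for tight geodesics on surfaces with many cusps by Budd and Lions [BL]. Theorem C covers the whole range between closed surfaces and ribbon graphs. Theorem A identifies its scale factor as the critical exponent.

**Volumes.** Mirzakhani and Zograf [MZ] found the asymptotics for bounded L, up to a constant. Aggarwal [A] treated the top-degree coefficients. Saad, Shenker and Stanford [SSS, §5.6] predicted the behaviour of $V_{g,1}(L)$ for L of order g from a matrix model.

Recently Wang et al. [W] and Liu and Xu [LX] determined the Mirzakhani–Zograf constant. The paper [W] obtains Theorem D for Lᵢ = o(√g). It also finds the ratios of adjacent coefficients of $V_{g,1}$ in all degrees, through the same trigonometric saddle point, and it compares the coefficients with a solvable model up to a factor $e^{O(\sqrt g)}$. Proposition 2.1 below gives all coefficients up to a factor 1+o(1). Our second moment argument needs that precision.

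### Method

Section 2 turns Mirzakhani's recursion into a Markov chain, in the spirit of Aggarwal's random walk. Section 3 deduces volume estimates and expected counts.

The upper bound on $\delta_X$ (Section 4) comes from an isoperimetric inequality for subsurfaces of bounded topology. It uses the ideas of tangles and filled subsurfaces from [MP, MT, WX]. The lower bound (Section 5) comes from a second moment count of long geodesics with very wide collars.

## 2. The coefficients of the volume polynomials

In this section n varies. A *state* is a tuple x = (g; d₁,…,dₙ) of nonnegative integers with n ≥ 1, χ ≥ 1 and

$$m:=3g-3+n-\sum d_i\ \ge 0.$$

Put p = Σ(2dᵢ+1) = 3χ−2m, and let ν be the number of indices with dᵢ = 0. Define [x] by

$$V_{g,n}(L)=\sum_d\,[g;d]\prod_i\frac{(L_i/2)^{2d_i}}{(2d_i+1)!}.$$

We use the orbifold convention $V_{1,1}(L)=(L^2+4\pi^2)/48$. The bracket of a tuple that is not a state is zero.

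We have the classical product

$$U(z)=\frac{z^3}{12}\prod_{j\ge1}\Big(1-\frac{z^2}{z_j^2}\Big),\qquad 2<z_1^2<\tfrac94,\qquad \sum_j z_j^{-2}=\frac{\pi^2}{10},\tag{2}$$

where the $\pi z_j$ are the positive roots of tan t = t. Let $f_\chi(p)\ge0$ be the coefficient of $z^{-p}$ in the Laurent series of $U^{-\chi}$ at 0. Set

$$R(x)=\frac{[x]}{\Gamma(\chi)f_\chi(p)}.$$

**Proposition 2.1.** *For fixed n, R(x) → 1/(4π) as g → ∞, uniformly in d.*

### 2.1. Known inputs

Write

$$b(z)=\frac{z^2}{U'(z)}=\frac{4\pi z}{\sin\pi z}=\sum_{l\ge0}b_lz^{2l}.$$

The numbers $b_l=8(1-2^{1-2l})\zeta(2l)$ increase from b₀ = 4 to 8. Mirzakhani's recursion [M1], in the form given in [MZ], states that for χ ≥ 2,

$$\begin{aligned}[x]=\sum_{l=0}^m b_l\Big\{&\sum_{j\ge2}(2d_j+1)\,[g;\,d_1+d_j+l-1,\,d_{\widehat{1j}}]\\&+2\sum_{u+v=d_1+l-2}[g-1;\,u,v,d_{\widehat1}]\\&+2\sum_{u+v=d_1+l-2}\ \sum_{\substack{g_1+g_2=g\\ I\sqcup J=\{2,\dots,n\}}}[g_1;u,d_I]\,[g_2;v,d_J]\Big\}.\end{aligned}\tag{3}$$

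Hats denote omitted indices. We call the terms in the three lines *merges*, *splits* and *products*. We always order the entries so that d₁ is smallest.

By [M2, Lemma 3.2], $[x]\le V_{g,n}(0)$ and $V_{g,n+1}(0)\le C\chi V_{g,n}(0)$. By [MZ], $V_{g,1}(0)\le C^g(2g)!$. Also $f_\chi(p)\ge12^\chi z_1^{-2m}\ge1$. Hence there is an absolute constant A ≥ 1 such that

$$R(x)\le A^\chi\quad\text{for all states }x.\tag{4}$$

Finally, Aggarwal's theorem [A] states that, uniformly over states with m = 0 and n = o(√g),

$$[x]\sim \frac{4^{3g-3+n}(6g-5+2n)!!}{24^g\,g!}.$$

Divide the right side by $\Gamma(\chi)12^\chi$. For n = 1 the quotient tends to 1/(4π), by Stirling's formula. Replacing n by n+1 multiplies it by (6g−3+2n)/(3χ) = 1+O(n/g). Therefore

$$R(x)\to\frac1{4\pi}\quad\text{uniformly when }m=0\text{ and }n=o(\sqrt g).\tag{5}$$

### 2.2. A Markov chain

For a state with χ ≥ 3 and for 0 ≤ l ≤ m, put

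$$p_l=p-3+2l,\qquad w_l=\frac{b_l\,f_{\chi-1}(p_l)}{(\chi-1)f_\chi(p)},\qquad q=\sum_l w_l.$$

**Lemma 2.2.** *With an absolute constant C,*

$$\sum_l w_lp_l=1,\qquad \sum_l l\,w_lp_l\ge\frac{5m}{3\chi},\qquad w_0\le\frac1{2\chi},\qquad q\le C\min(\chi^{-1/2},n^{-1}).$$

*Proof.* Take coefficients in the identity $(\chi-1)U^{-\chi}=b(z)z^{-3}(-z\partial_z)U^{1-\chi}$. For every integer p this gives

$$(\chi-1)f_\chi(p)=\sum_l b_l\,p_l\,f_{\chi-1}(p_l).\tag{6}$$

This is the first claim. Replacing b by zb′/2, and separately differentiating (2), gives

$$f_\chi(p)\sum_l l\,w_lp_l=[z^{-p}]\,U^{-\chi}\sum_{k\ge1}\zeta(2k)z^{2k},\qquad \frac m\chi f_\chi(p)=[z^{-p}]\,U^{-\chi}\sum_{k\ge1}\sum_jz_j^{-2k}z^{2k}.$$

We have $\zeta(2k)\ge\frac53\sum_jz_j^{-2k}$. Indeed, equality holds for k = 1, and the right side is less than 1 for k ≥ 2. This proves the second claim.

By (2), $f_{\chi-1}(p_l)\le f_\chi(p+2l)/12$. Taking l = 0 proves the third claim.

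Since $b_l$ increases, (6) gives $f_\chi(p+2)\le f_\chi(p)$ for p ≥ 3. For every p, (2) gives $f_\chi(p+2)\le z_1^2f_\chi(p)$. Hence $w_l\le C/\chi$ for all l, and the terms with l ≤ √χ contribute $O(\chi^{-1/2})$ to q. So do the remaining terms, because for them $p_l\ge\sqrt\chi$, while $\sum_{l\ge1}w_lp_l\le2$. Finally, if n ≥ 6 then every $p_l\ge n/2$, so q ≤ 2/n. ∎

Assume g ≥ 1 and divide (3) by $\Gamma(\chi)f_\chi(p)$. The merges and splits become a nonnegative combination of values of R. Those with index l lead to states with parameters (χ−1, $p_l$, m−l).

For given l, the merges have total weight $w_l(p-2d_1-1)$ and the splits have total weight $w_l(2d_1+2l-2)$. The sum is $w_lp_l$. The only exception is d₁ = l = 0, when the merges have weight w₀(p−ν) and there are no splits.

The total weight is therefore $\kappa=1+w_0(3-\nu)\mathbf 1_{\nu\ge1}$. Normalizing the weights gives a Markov operator P with

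$$R=\kappa\,PR+Q,\qquad|\kappa-1|\le\nu/\chi,\tag{7}$$

where Q ≥ 0 is the contribution of the products.

### 2.3. A Lyapunov function

Fix a small absolute constant ε ≤ 1/(9A); one more condition on it appears in Lemma 2.4. Then fix θ ≥ 100 with $\theta^\varepsilon\ge2A$, and put a = θ². In the rest of this section, C may depend on ε and θ, while C₀ may not.

Call a state *regular* if n ≤ εχ. Regular states have g ≥ 1. Define

$$H=\theta^np^{-a}\chi^{-2},\qquad W=1+\frac{2\nu^2}\chi+H.$$

For large χ, the inequality $n>\chi^{1/16}$ implies $H\ge\chi^{10}$. Hence, for large χ,

$$n^4\chi^{-3/2}\le\chi^{-5/4}+H/\chi.\tag{8}$$

**Lemma 2.3.** *At regular states with χ large,*

$$PW\le W-\frac{2\nu}{\chi}-\frac34H+C\chi^{-5/4},\qquad \kappa PW\le W-\frac12H+C\chi^{-5/4}.$$

*Proof.* Every transition deletes the entry d₁, which is zero if ν ≥ 1. The transitions that create a new zero entry have total weight at most (3n+4)q. Thus $P(\nu^2)\le\nu^2-\nu+Cn^3\chi^{-1/2}$, and

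$$P(2\nu^2/\chi)\le2\nu^2/\chi-2\nu/\chi+Cn^3\chi^{-3/2}.$$

Next let n be large, and put $t=p/p_l\le n/(n-3)$. The merges with index l have weight at most $w_lp_l\,t$. Since 2d₁+1 ≤ p/n, the splits have weight at most

$$w_l(p/n+2l)=w_lp_l\,\big(1-t+O(1/n)\big).$$

Merges lower n by one and splits raise it by one. Using $\sum w_lp_l=1$ and $t^a(1-t)\le1/a$, we obtain, as n → ∞,

$$\frac{\kappa P(\theta^np^{-a})}{\theta^np^{-a}}\le\max_{t}\ t^a\Big(\frac t\theta+\theta\big(1-t+O(1/n)\big)\Big)\le\frac2\theta+o(1).$$

So PH ≤ H/8 once n exceeds a constant. For smaller n we have $PH\le C\chi^{-2}$. Together with (8), these bounds give the first inequality.

The second follows from the first, using (7), (8) and (ν/χ)W ≤ ν/χ + 2n³/χ² + εH. ∎

**Lemma 2.4.** *R ≤ CW at all states, and $Q\le C(H+\chi^{-5/4})$ at regular states.*

*Proof.* Let M(χ) be the maximum of 1 and of R/W over all states with parameter at most χ. By (4), $M(\chi)\le A^\chi$. At irregular states with χ large, $W\ge H\ge A^\chi\ge R$. So consider a regular state with χ large.

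A product term involves states x₁, x₂ with χ₁+χ₂ = χ−1 and $p(x_1)+p(x_2)=p_l$. The convolution of $f_{\chi_1}$ and $f_{\chi_2}$ is $f_{\chi-1}$. Hence

$$Q\le4q\sum_{(g_1,I):\ \chi_1\le\chi_2}B(\chi_1,\chi_2)\,\max R(x_1)R(x_2),$$

where B is the beta function and the maximum is over l, u, v. Write j = χ₁.

*Terms with j ≤ εχ.* Given j, the set I determines g₁, and |I| ≤ j+1. So there are at most $\binom{n+j}{j+1}$ terms. Moreover $B(j,\chi_2)\le(j-1)!\,(2/\chi)^j$ and $R(x_1)\le A^j$. The product of these three bounds is at most

$$\frac{n+j}{j^2}\Big(\frac{2A(n+j)}\chi\Big)^j\le C_0\,\frac{n^2}{\chi}\,2^{-j}.$$

The state x₂ has at most n entries, χ₂ ≥ χ/2, and p(x₂) ≥ max(1, p−3j−3). The last inequality gives p/p(x₂) ≤ 1+(3j+4)²/p ≤ 1+49j²/n. Therefore

$$W(x_2)\le1+4n^2/\chi+4H\,(1+49j^2/n)^a.$$

Since $\sum_{j\ge1}2^{-j}(1+49j^2/n)^a\le1+C/n$, these terms contribute at most

$$C_0\,M(\chi-1)\,\frac{qn^2}\chi\Big(1+\frac{n^2}\chi+\Big(1+\frac Cn\Big)H\Big).$$

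By Lemma 2.2, qn²/χ ≤ C₀n/χ ≤ C₀ε. We take ε small in terms of C₀. Then, by Lemma 2.2 and (8), the contribution is at most

$$M(\chi-1)\,\big(H/2+C\chi^{-5/4}\big).\tag{9}$$

*Terms with j > εχ.* There are at most $\chi2^{\varepsilon\chi}$ such terms. Each has $B(j,\chi_2)\le2\binom{\chi-1}{j}^{-1}\le2\cdot8^{-\varepsilon\chi}$. Also $W(x_1)W(x_2)\le C\chi^2\theta^n\le C\chi^{a+4}W(x)$. So for large χ these terms contribute at most

$$2^{-\varepsilon\chi}\,W(x)\max_{\chi_1+\chi_2=\chi-1}M(\chi_1)M(\chi_2).\tag{10}$$

Combining (7), (9), (10) and Lemma 2.3 gives, for large χ,

$$M(\chi)\le(1+C\chi^{-5/4})M(\chi-1)+2^{-\varepsilon\chi}\max_{\chi_1+\chi_2=\chi-1}M(\chi_1)M(\chi_2).$$

Thus a bound $M(\chi)=O(\rho^\chi)$ implies $M(\chi)=O\big(1+\sum_{i\le\chi}(2^{-\varepsilon}\rho)^i\big)$. If $2^{-\varepsilon}\rho<1$, then M is bounded. Otherwise we may replace ρ by $2^{-\varepsilon/2}\rho$. Starting from ρ = A, finitely many repetitions show that M is bounded. The bound on Q now follows from (9) and (10). ∎

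### 2.4. Proof of Proposition 2.1

By (7), (8) and Lemmas 2.3 and 2.4, at regular states with χ large,

$$|R-PR|\le C(\nu/\chi+H+\chi^{-5/4})\le C'(W-PW)+C''\chi^{-5/4}.$$

Fix a large integer K. Start the chain at a state x₀ with n fixed and parameter χ₀ → ∞, so that W(x₀) = 1+o(1). Stop at the first state $x_*$ that is irregular or has χ = K.

Each step lowers χ by one, and W ≥ 1. Summing the last inequality and Lemma 2.3 along the chain therefore gives

$$|R(x_0)-\mathbb ER(x_*)|+\mathbb E[W(x_*)-1]\le CK^{-1/4}+o(1).\tag{11}$$

At regular states κ ≤ 10/9, so Lemma 2.2 gives Pm ≤ (1−3/(2χ))m. Hence

$$\mathbb P\big(\chi(x_*)=K,\ m(x_*)\ge1\big)\le\frac{3\chi_0}2\prod_{i=K+1}^{\chi_0}\Big(1-\frac3{2i}\Big)=O_K(\chi_0^{-1/2}).$$

There are only finitely many states with χ = K, so this event contributes o(1) to $\mathbb E|R(x_*)-1/(4\pi)|$. Off this event there are two cases.

- The state $x_*$ has $n>\chi^{1/16}$. Then W ≥ 2, so |R−1/(4π)| ≤ C(W−1). By (11), this case contributes at most $CK^{-1/4}+o(1)$.
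- The state $x_*$ has $n\le\chi^{1/16}$. Then it is regular, so χ = K and m = 0. By (5), $|R(x_*)-1/(4\pi)|$ tends to zero uniformly as K → ∞.

Let χ₀ → ∞ and then K → ∞. All estimates are uniform in the entries of x₀. ∎

## 3. Volumes and expected counts

### 3.1. Proof of Theorem D

Put

$$s(y)=\frac{\sinh(y/2)}{y/2}=\prod_{j\ge1}\Big(1+\frac{y^2}{4\pi^2j^2}\Big).$$

For z ∈ (0,1], let Z be the integer-valued random variable with generating function

$$\mathbb E\,t^Z=\prod_j\Big(\frac{1-z^2/z_j^2}{1-tz^2/z_j^2}\Big)^{\chi}\ \prod_i\frac{s(zL_i\sqrt t)}{s(zL_i)}.$$

All coefficients of $V_{g,n}$ are positive. Summing Proposition 2.1 over d therefore gives, uniformly in L and z,

$$V_{g,n}(L)=\Big(\frac1{4\pi}+o(1)\Big)\frac{\Gamma(\chi)}{U(z)^{\chi}}\prod_i\big(z\,s(zL_i)\big)\ \mathbb P(Z=3g-3+n).\tag{12}$$

The variable Z is a sum of independent Bernoulli variables and geometric variables of ratio at most 1/2. A summand of variance v has third absolute central moment at most Cv. Its characteristic function has modulus at most $e^{-cvt^2}$ on [−π,π].

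Fourier inversion thus bounds every point mass of Z by $C(1+\operatorname{Var}Z)^{-1/2}$. Combined with Lyapunov's theorem and dominated convergence, it also gives

$$\mathbb P(Z=k)\sim(2\pi\operatorname{Var}Z)^{-1/2}\quad\text{if }\operatorname{Var}Z\to\infty\text{ and }k-\mathbb EZ=o(\sqrt{\operatorname{Var}Z}).\tag{13}$$

Differentiating the generating function gives

$$2\,\mathbb EZ=3\chi-\chi\frac{zU'}{U}+\frac{z|L|}2+O(n),\qquad4\operatorname{Var}Z=-\chi(z\partial_z)^2\log U+\frac{z|L|}2+O(n).$$

By (2), $-(z\partial_z)^2\log U\asymp z^2$ on (0,1], and zU′/U decreases from 3 to 0 there. In particular (1) has a unique solution, and

$$\delta|L|\le6\chi,\qquad\chi\delta^2+\delta|L|\asymp\chi.\tag{14}$$

At z = δ we get $\mathbb EZ=3g+O(1)$ and 4 Var Z = σ²+O(1), with σ² ≍ χ. Now (12) and (13) prove Theorem D. ∎

For a fixed number of entries, R is bounded. So the same argument gives an upper bound for every stable type (h,b) with b ≥ 1, all lengths y, and all z ∈ (0,1]. With χ′ = 2h−2+b,

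$$V_{h,b}(y)\le C_b\,\frac{\Gamma(\chi')}{U(z)^{\chi'}}\ \frac{\prod_i z\,s(zy_i)}{\sqrt{1+\chi'z^2+z|y|}}.\tag{15}$$

### 3.2. Expected counts

From now on, put

$$r=1/\delta\ge1,\qquad\varphi(x)=\frac{\cosh\delta x-1}{x}=\tfrac12\,x\,\delta^2s(\delta x)^2.$$

A *piece* of X is a component Y of the surface obtained by cutting X along disjoint interior simple closed geodesics. Its *frontier* consists of the cutting geodesics that have Y on exactly one side.

**Proposition 3.1.** *Fix k ≥ 1 and A₀ > 0. Consider ordered k-tuples of disjoint interior simple closed geodesics, with lengths xᵢ ≤ A₀ r log g. The following estimates are uniform.*

*(a) The expected number of tuples with connected complement has density (1+o(1))∏φ(xᵢ).*

*(b) The expected number of tuples with disconnected complement has density $O(g^{-1/2})\prod\varphi(x_i)$.*

*(c) The expected number of pieces with Euler characteristic −k, total boundary length at most A₀ r log g, and frontier length at most ℓ is at most $(\log g)^Cg^{-k}e^{\delta\ell/2}$.*

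*Proof.* We use Mirzakhani's integration formula [M1]; see also [MP]. For each mapping class group orbit of tuples, the density is

$$c\,\frac{V_{\rm cut}(x)}{V_{g,n}(L)}\prod x_i.$$

Here $V_{\rm cut}$ is the product of the volumes of the moduli spaces of the components of the cut surface. The constant c is bounded in terms of k, and equals $2^{-k}$ when the complement is connected.

(a) Apply (12) with z = δ to $V_{g,n}(L)$ and to $V_{g-k,n+2k}(L,x,x)$. The two have the same χ. The means and variances of the two variables Z differ by O(log g). By (13), the ratio of the volumes is (1+o(1))∏δ²s(δxᵢ)².

(b) Given the Euler characteristics of the components, there are boundedly many orbits. For fixed t,

$$\sum_{\chi_1+\dots+\chi_t=N,\ \chi_i\ge1}\ \prod_i\Gamma(\chi_i)\le C_t\,\Gamma(N-t+1).\tag{16}$$

Apply (15) with z = δ to each component, discarding the square root, and divide by the formula in Theorem D. Since t ≥ 2, the result is at most C√χ·Γ(χ−1)Γ(χ)⁻¹∏φ(xᵢ).

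(c) Cut only along the geodesics adjacent to Y. If Y has b boundary components, its volume polynomial has degree 3k−b. Since U(δ) ≤ δ³, its value is at most

$$C(r\log g)^{3k-b}\le(\log g)^{C}\,U(\delta)^{-k}\delta^b.$$

Apply (15) with z = δ to the other components. There are boundedly many of them, and Y contains at most A₀ r log g of the length of ∂X. So by (14), the square root in (15) is at least c√χ for one of them. This cancels the factor σ in Theorem D.

By (16), the sum of $V_{\rm cut}/V_{g,n}(L)$ over the possible complements of Y is therefore at most

$$(\log g)^C\,\frac{\Gamma(\chi-k)}{\Gamma(\chi)}\prod_{\text{cut curves}}\delta^2\prod_{\text{frontier}}s(\delta x_i).$$

Use $s(y)\le e^{y/2}$ and integrate against ∏xᵢdxᵢ. ∎

### 3.3. Two geometric lemmas

**Lemma 3.2.** *Let Y be a compact hyperbolic surface with geodesic boundary, and let 0 < η ≤ 1. Suppose that every essential loop based in a set E ⊂ Y has length at least 2η. Then E has a 4r-dense subset with at most C(η⁻² Area(Y) + ℓ(∂Y)/r) points.*

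We call such a subset a *net*.

*Proof.* Take a maximal 4r-separated subset of E. Its points at distance greater than r from ∂Y are centres of disjoint embedded discs of radius η. For the other points, the nearest boundary points are 2r-separated. The number of boundary components is O(Area(Y)). ∎

**Lemma 3.3.** *Consider disjoint interior simple closed geodesics of X, each of length at most T. Suppose that two distinct lifts of these geodesics are at distance at most ω. Then the cut surface contains a piece that is a pair of pants, whose boundary consists of either*

- *one side of a cut geodesic and two curves of total length at most T+2ω, or*
- *two sides of cut geodesics and one curve of length at most 2T+2ω.*

*Proof.* Let u ≤ ω be the least distance between distinct lifts. The open collars of width u/2 in $\hat X$ are disjoint and embedded. So a segment realizing u projects to a simple essential arc in the cut surface. Take a regular neighbourhood of this arc together with the boundary components it touches, and tighten its boundary to geodesics. ∎

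## 4. The upper bound in Theorem A

Let G ⊂ X be a finite connected graph with geodesic edges. Let k(G)+1 be the rank of the image of π₁G in Π. Let F(G) be a regular neighbourhood of G in $\hat X$, together with all compact complementary components that are discs or annuli. Then F(G) is π₁-injective and has Euler characteristic −k(G). We use two further properties.

**(F1)** If k(G) ≥ 1, the boundary curves of F(G) are essential and pairwise non-isotopic. So F(G) is isotopic to a piece of X with boundary length at most 2ℓ(G).

**(F2)** If G ⊂ G′, then either k(G′) > k(G), or F(G′) deformation retracts onto F(G).

To prove (F2), note that G′ cuts each complementary disc or annulus of G into discs and annuli. So we may take F(G) inside the interior of F(G′). No component of the difference is a disc, and hence k(G′) ≥ k(G). If equality holds, all components are annuli. None has both boundary circles on F(G), since such annuli were filled. They are therefore collars.

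**Lemma 4.1.** *Fix K ≥ 1. Whp, for each 1 ≤ k ≤ K, every G with k(G) ≥ k has length greater than (k−½) r log g.*

*Proof.* Adding an edge to a connected graph raises k(G) by at most one. So a counterexample contains a connected subgraph with k(G) = k. By (F1), it gives a piece of Euler characteristic −k and boundary length at most (2k−1) r log g. By Proposition 3.1(c), the expected number of such pieces is at most $(\log g)^Cg^{-1/2}$. ∎

Since $\delta_X\le1$, the upper bound is trivial if δ → 1. Passing to subsequences, we may assume that δ stays bounded away from 1. Then δ|L| ≥ cg, so the hypothesis of Theorem A gives $L_i\ge rg^{-o(1)}$.

By Proposition 3.1(a) and (b), whp no interior simple closed geodesic is shorter than r/log g. A shortest closed geodesic is simple, possibly a boundary component. So whp the systole satisfies

$$\operatorname{sys}(X)\ge rg^{-o(1)}.\tag{17}$$

**Lemma 4.2.** *Fix ε ∈ (0,1), and put T = (1−ε) r log g. Whp, any two points of X are joined by at most $g^{o(1)}$ geodesic segments of length at most T.*

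*Proof.* Choose K with (K+2)(1−ε) < K−½. Assume (17) and the conclusion of Lemma 4.1. We use the following consequence of (17): an orbit of a cyclic subgroup of Π has at most $1+2T/\operatorname{sys}(X)=g^{o(1)}$ points in any ball of radius T.

*Step 1: segments of length at most (r log g)/9.* Let α₁, α₂, … be the segments of this length between two given points. Any three of them form a graph of length less than ½ r log g, which must have k(G) ≤ 0. So the loops αᵢα₁⁻¹ commute pairwise. Since Π is free, they lie in one cyclic subgroup. Their number is therefore at most $g^{o(1)}$.

*Step 2: all segments lie in one small subsurface.* Fix x, y ∈ X. Choose segments α₁, α₂, … from x to y, of length at most T, as follows. Put $G_j=\alpha_1\cup\dots\cup\alpha_j$. Whenever possible, choose $\alpha_{j+1}$ not homotopic, with fixed endpoints, into $F(G_j)$.

By (F2), $k(G_j)\ge j-2$. For j ≤ K+2 we have $\ell(G_j)<(K-\frac12)r\log g$, and hence $k(G_j)<K$. So the process stops at some j ≤ K+1.

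Put $\Pi'=\pi_1F(G_j)$. For suitable lifts $\tilde x,\tilde y$, the number of segments is at most

$$\#\{h\in\Pi':d(\tilde x,h\tilde y)\le T\}.\tag{18}$$

If Π′ is cyclic, we are done.

*Step 3: counting in the subsurface.* Otherwise, by (F1), Π′ is the group of a piece Y with area O(1) and boundary length O(r log g). Nearest-point projection onto the convex set $\tilde Y\subset\mathbb H^2$ is Π′-equivariant and 1-Lipschitz. So (18) is at most the number of homotopy classes of paths of length at most T between two given points of Y.

By Lemma 3.2 and (17), Y has a net with $g^{o(1)}$ points. Divide a path into ten equal parts, and move the nine division points to the net. The path becomes homotopic to a concatenation of ten geodesic segments, each of length at most T/10+8r ≤ (r log g)/9. There are $g^{o(1)}$ choices for the net points. By Step 1, there are $g^{o(1)}$ choices for the segments. ∎

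By Lemma 3.2, (14) and (17), X has a net with at most $g^{1+o(1)}$ points. A loop of length at most m(T−8r), based at a net point, is homotopic to a concatenation of m geodesic segments of length at most T between net points. By Lemma 4.2, there are at most $(g^{1+o(1)})^m$ such concatenations.

Letting m → ∞ with X fixed, we get whp

$$\delta_X\le\frac{(1+o(1))\log g}{T-8r}=\frac{1+o(1)}{1-\varepsilon}\,\delta.$$

Since ε is arbitrary, this proves the upper bound.

## 5. The lower bound in Theorem A

This section needs no hypothesis on L. Fix an integer k ≥ 3, and put

$$T=\Big(k-\frac12\Big)r\log g,\qquad\omega=\Big(1-\frac1{4k}\Big)r\log g,\qquad\mu=\int_{T-r}^T\varphi\ \asymp\ \frac{g^{k-1/2}}{\log g}.$$

Call a geodesic *wide* if it is simple, closed, interior and nonseparating, has length in [T−r,T], and any two of its distinct lifts are at distance greater than ω. Let N be the number of wide geodesics.

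**Step 1: 𝔼N ∼ μ.** Without the condition on lifts, the expected count is (1+o(1))μ, by Proposition 3.1(a).

Suppose γ fails that condition. By Lemma 3.3, it is a boundary curve of a pair of pants with total boundary length at most 4T+2ω and frontier length at most 2T+2ω. (In the second case of that lemma, γ is not part of the frontier.) By Proposition 3.1(c), the expected number of such γ is at most

$$3(\log g)^Cg^{-1}e^{\delta(T+\omega)}=3(\log g)^Cg^{k-\frac12-\frac1{4k}}=o(\mu).$$

**Step 2: wide geodesics cannot cluster.** This step is deterministic. Let E be the union of the wide geodesics. Every essential loop based in E has length at least ω. So by Lemma 3.2 and (14), E has a net 𝒩 with at most Cg points.

We claim that *at most $|\mathcal N|^{k-1}$ wide geodesics pass within 4r of any given point x ∈ X.*

Given such a geodesic γ, choose equally spaced points $y_0,\dots,y_k=y_0$ on it, with d(y₀,x) ≤ 4r. Put $x_0=x_k=x$. For 0 < i < k, choose xᵢ ∈ 𝒩 within 4r of yᵢ. Then γ is freely homotopic to a concatenation of paths from $x_{i-1}$ to $x_i$, each of length at most T/k+8r.

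There is only one homotopy class of paths from $x_{i-1}$ to $x_i$ with this length bound. A second class would give a path from $y_{i-1}$ to $y_i$, of length at most T/k+16r < ω, that is not homotopic to the chosen subarc of γ. Since γ is wide, a lift of this path has both ends on the same lift of γ. Its length is then at least (1−1/k)(T−r) > ω, a contradiction.

Hence $(x_1,\dots,x_{k-1})$ determines γ, which proves the claim.

**Step 3: N ≥ μ/2 whp.** A wide geodesic is covered by O(log g) balls of radius r. By Step 2, it meets at most $Cg^{k-1}\log g=o(\mu)$ other wide geodesics. Disjoint pairs are counted by Proposition 3.1(a) and (b). Thus

$$\mathbb E\,N(N-1)\le(1+o(1))\mu^2+o(\mu)\,\mathbb EN=(1+o(1))\mu^2.$$

Chebyshev's inequality gives N ≥ μ/2 whp.

**Step 4: orbit growth.** Suppose N ≥ μ/2. By pigeonhole, some x ∈ 𝒩 lies within 4r of at least $g^{k-2}$ wide geodesics. Fix a lift o of x. Since x ∈ E, the orbit Πo is ω-separated.

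For each of these geodesics, choose a lift passing within 4r of o, and a generator h of its stabilizer. Let Σ be the set of these elements and their inverses.

Write $(u|v)_o=\frac12\big(d(o,u)+d(o,v)-d(u,v)\big)$ for the Gromov product. If h ∈ Σ has translation length ℓ, then ℓ ≤ d(o,ho) ≤ ℓ+8r and d(o,h²o) ≥ 2ℓ. Hence

$$T-r\le d(o,ho)\le T+8r,\qquad(ho\,|\,h^{-1}o)_o\le8r.$$

There is an absolute constant D such that, for all points of ℍ²,

$$(u|v)_o\ge\min\{(u|y)_o,(y|v)_o\}-D.\tag{19}$$

Say that h′ *may follow* h if $(h^{-1}o\,|\,h'o)_o\le8r+D$. By (19), for all h, h′ ∈ Σ, at least one of h′ and h′⁻¹ may follow h. So there are at least $g^{(k-2)m}$ admissible words h₁⋯hₘ of length m.

We show that these words represent distinct elements of Π. Put oᵢ = h₁⋯hᵢo. Admissibility says that $(o_{i-1}|o_{i+1})_{o_i}\le8r+D$. We claim that

$$(o_{i-1}|o_m)_{o_i}\le8r+2D\qquad(1\le i\le m).$$

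This is trivial for i = m. If it holds for i+1, then for large g,

$$(o_{i+1}|o_m)_{o_i}=d(o_i,o_{i+1})-(o_i|o_m)_{o_{i+1}}>8r+2D.$$

Admissibility and (19) then give the claim for i.

Taking i = 1 shows that o₁ is within O(r) of the segment [o,oₘ]. It is also at distance T+O(r) from o. So oₘ determines o₁ up to distance O(r). The orbit is ω-separated and ω/r → ∞, so oₘ determines h₁. By induction, it determines the whole word.

The ball of radius m(T+8r) about o thus contains at least $g^{(k-2)m}$ orbit points. Therefore, whp,

$$\delta_X\ge\frac{(k-2)\log g}{T+8r}\ge\frac{k-2}k\,\delta.$$

Since k is arbitrary, Theorem A follows. ∎

## 6. The remaining statements

**Proof of Theorem C.** Fix t > 0, and call a primitive closed geodesic *short* if its length is at most tr. Call a short interior geodesic *isolated* if it is simple and meets no other short geodesic.

A self-crossing short geodesic, or two crossing short geodesics, form a graph G with k(G) ≥ 1 and length at most 2tr. By Lemma 4.1, which holds for every L, whp all short interior geodesics are isolated. It therefore suffices to treat the isolated ones.

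Distinct isolated geodesics are disjoint. Conversely, consider a k-tuple of disjoint short simple interior geodesics, one of which is not isolated. That geodesic has two distinct lifts at distance at most tr. By Lemma 3.3, adding at most two curves to the tuple gives a disconnecting multicurve, all of whose components have length at most 4tr. By Proposition 3.1(b), the expected number of such tuples is $O(g^{-1/2})$.

By Proposition 3.1(a) and (b), the k-th factorial moment measure of the rescaled lengths of isolated geodesics therefore converges on $[0,t]^k$ to

$$\prod_{i=1}^k\frac{\cosh u_i-1}{u_i}\,du_i.$$

This holds for every k, so the method of moments gives the Poisson limit. ∎

**Proof of Corollary B.** (1) We use the theorems of Patterson, Sullivan and Lax–Phillips; see [Bo]. They state that $\hat X$ has an L² eigenvalue if and only if $\delta_X>1/2$, and that the lowest eigenvalue is then $\delta_X(1-\delta_X)$. In (1), δ = 1/2 corresponds to |L| = π²χ ∼ 2π²g. Now apply Theorem A.

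(2) Let Δ be the critical exponent of the random ribbon graph. By [T, Corollary 1.8], for fixed g and L, the law of $\alpha\delta_X$ on $\mathcal M_{g,n}(\alpha L)$ converges to the law of Δ in Wasserstein distance as α → ∞.

Choose $\alpha_g$ so large that $\alpha_g|L|/g\to\infty$, and that the laws of $\alpha_g|L|\delta_X/(12g)$ and |L|Δ/(12g) are within 1/g. The hypothesis of Theorem A is invariant under scaling L, so the theorem applies to the sequence $\alpha_gL$. It shows that the first variable tends to 1 in probability. Hence so does the second. ∎

## References

[A] A. Aggarwal, *Large genus asymptotics for intersection numbers and principal strata volumes of quadratic differentials*, Invent. Math. 226 (2021).

[BGL] S. Barazer, A. Giacchetto, M. Liu, *Length spectrum of large genus random metric maps*, arXiv:2312.10517.

[BL] T. Budd, T. Lions, *The tight length spectrum of large-genus random hyperbolic surfaces with many cusps*, arXiv:2506.02611.

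[Bo] D. Borthwick, *Spectral Theory of Infinite-Area Hyperbolic Surfaces*, 2nd ed., Birkhäuser, 2016.

[JL] S. Janson, B. Louf, *Unicellular maps vs. hyperbolic surfaces in large genus: simple closed curves*, Ann. Probab. 51 (2023).

[LX] K. Liu, H. Xu, *Uniform asymptotics and the Weil–Petersson constant*, arXiv:2610.33752.

[M1] M. Mirzakhani, *Simple geodesics and Weil–Petersson volumes of moduli spaces of bordered Riemann surfaces*, Invent. Math. 167 (2007).

[M2] M. Mirzakhani, *Growth of Weil–Petersson volumes and random hyperbolic surfaces of large genus*, J. Differential Geom. 94 (2013).

[MP] M. Mirzakhani, B. Petri, *Lengths of closed geodesics on random surfaces of large genus*, Comment. Math. Helv. 94 (2019).

[MT] L. Monk, J. Thomas, *The tangle-free hypothesis on random hyperbolic surfaces*, Int. Math. Res. Not. (2022).

[MZ] M. Mirzakhani, P. Zograf, *Towards large genus asymptotics of intersection numbers on moduli spaces of curves*, Geom. Funct. Anal. 25 (2015).

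[SSS] P. Saad, S. Shenker, D. Stanford, *JT gravity as a matrix integral*, arXiv:1903.11115.

[T] H. Talbott, *Critical exponents on hyperbolic surfaces with long boundaries and the asymptotic Weil–Petersson form*, arXiv:2501.08447.

[W] Q. Wang, Z. Li, B. Qiu, S. Wang, Y. Zhong, K. Chen, R. Xia, *Uniform large-genus asymptotics of Weil–Petersson volumes*, arXiv:2610.35492.

[WX] Y. Wu, Y. Xue, *Random hyperbolic surfaces of large genus have first eigenvalues greater than 3/16 − ε*, Geom. Funct. Anal. 32 (2022).
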